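\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\nmod}{mod}

\begin{document}

\title[Branched covers without quasiregular models]{Branched covers of spheres without quasiregular models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, for every $n\ge 3$, a branched cover $\s^n\to\s^n$ which is not topologically equivalent to a quasiregular map. This answers a question of Heinonen and Semmes. The map is a composition of two winding maps and a homeomorphism, and it is not equivalent to a branched quasisymmetry between any doubling, linearly locally contractible spheres. We also show that the local version of the question has a negative answer, in dimension three already for degree two, and that the least dilatation in the topological class of a quasiregular map is not bounded in terms of the degree.
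\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this article we show that Sto\"ilow's topological characterization of holomorphic maps has no analogue in dimensions $n\ge 3$.

Recall that a map $f\colon \s^n\to\s^n$ is a \emph{branched cover} if it is continuous, open, discrete, and sense-preserving. Maps $f\colon X\to Y$ and $g\colon X'\to Y'$ are \emph{topologically equivalent} if there are homeomorphisms $\phi\colon X\to X'$ and $\psi\colon Y\to Y'$ for which
\begin{equation}
\label{TE}\tag{TE}
g=\psi\circ f\circ \phi^{-1}.
\end{equation}
By Sto\"ilow's theorem \cite{Stoilow}, each branched cover of $\s^2$ is topologically equivalent to a rational map.

In higher dimensions the place of holomorphic maps is taken by quasiregular maps. A continuous map $g$ of class $W^{1,n}_{\mathrm{loc}}$ is \emph{$K$-quasiregular} if
\begin{equation}
\label{QR}\tag{QR}
\frac1K\max_{|e|=1}|Dg(x)e|^n\le J_g(x)\le K\min_{|e|=1}|Dg(x)e|^n
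\end{equation}
almost everywhere. The least such $K\ge1$ is the \emph{dilatation} $K(g)$. Reshetnyak proved that non-constant quasiregular maps of $\s^n$ are branched covers; see Rickman \cite{Ri}. In their problem list of 1997, Heinonen and Semmes \cite[Question 28]{HS} asked for the converse.

\begin{question}
Is every branched cover $\s^n\to\s^n$, $n\ge3$, topologically equivalent to a quasiregular map?
\end{question}

The answer is positive for piecewise linear branched covers. Martio and Srebro \cite{MS} in dimension three, and Luisto and Prywes \cite{LuP} in general, give conditions on the image of the branch set under which a branched cover is equivalent to a piecewise linear one. Wildness of the branch set is not in itself an obstruction, as the maps of Heinonen and Rickman \cite{HR} show. The known obstructions do not apply to spheres. The theorem of Zorich and Rickman's Picard theorem \cite{Ri} concern the behavior of a map at infinity, and the examples of Donaldson and Sullivan \cite{DS} concern the underlying $4$-manifolds. To our knowledge, the question has been open in every dimension $n\ge3$.

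\subsection{Compositions of winding maps}

We write $\R^n=\C\times\R^{n-2}$ and $\s^n=\R^n\cup\{\infty\}$. The basic example of a quasiregular map with branching is
\[
w\colon \s^n\to\s^n,\qquad (z,t)\mapsto (z^2/|z|,t).
\]
We call $w$ and its conjugates by rotations \emph{winding maps}. We say that $f$ is \emph{locally equivalent to a quasiregular map at $x$} if the restriction $f\colon U\to fU$ to some neighborhood $U$ of $x$ is topologically equivalent to a quasiregular map between domains of $\R^n$.

Our first main theorem answers the question in the negative.

\begin{thm}
\label{thm:main}
Let $n\ge3$. There are winding maps $v$ and $w$ and a homeomorphism $h\colon\s^n\to\s^n$, smooth outside one point, for which the branched cover
\[
f=v\circ h\circ w\colon \s^n\to\s^n
\]
of degree four is not topologically equivalent to a quasiregular map. The map $f$ is, however, locally equivalent to a quasiregular map at every point.
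\end{thm}

Thus the existence of a quasiregular model is not a local property, and it is not preserved under composition. The theorem has the following finite version.

\begin{thm}
\label{thm:finite}
Let $n\ge3$. There are a constant $c=c(n)>0$ and quasiregular maps $f_M\colon\s^n\to\s^n$, $M\ge3$, of degree four for which
\[
K(g)\ge c(\log M)^{(n-1)/3}
\]
whenever $g\colon \s^n\to\s^n$ is a quasiregular map topologically equivalent to $f_M$.
\end{thm}

\subsection{Branched quasisymmetries and hyperbolic fillings}

The difficulty is that the homeomorphisms in \eqref{TE} are arbitrary, so that neither the size nor the shape of any given set is under control. We meet it by viewing quasiregular maps as branched quasisymmetries, as do Lindquist and Pankka \cite{LP}.

Following Guo and Williams \cite{GW} and \cite{LP}, a continuous map $f\colon X\to Y$ of metric spaces is a \emph{branched $\eta$-quasisymmetry}, for a homeomorphism $\eta$ of $[0,\infty)$, if
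\begin{equation}
\label{BQS}\tag{BQS}
\diam fE\le \eta\left(\frac{\diam E}{\diam E'}\right)\diam fE'
\end{equation}
whenever the continua $E$ and $E'$ meet. Quasiregular maps of spheres have this property. Lindquist and Pankka show that, between compact doubling spaces of bounded turning, discrete and open branched quasisymmetries extend to vertical quasi-isometries of finite multiplicity between hyperbolic fillings. Conversely, the boundary trace of such a map of fillings is a branched quasisymmetry. In this picture a quasiregular map is governed by what it does to continua, and only a bounded amount of its combinatorics is visible from each vertex of the filling.

We prove Theorem \ref{thm:main} by producing, for any choice of metrics, a vertex from which too much is visible. The analytic definition \eqref{QR} plays no role in this, and we obtain a stronger result.

\begin{thm}
\label{thm:metric}
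Let $f$ be the map in Theorem \ref{thm:main}. Let $X$ and $Y$ be metric spaces homeomorphic to $\s^n$, where $X$ is linearly locally contractible and $Y$ is doubling and has bounded turning. Then no branched quasisymmetry $X\to Y$ is topologically equivalent to $f$.
\end{thm}

By \cite[Theorem 1.5]{LP}, if $X$ is also doubling, then $f$ is not equivalent to the trace of a vertical quasi-isometry $\widehat X\to\widehat Y$ of finite multiplicity. The assumption on $X$ cannot be dropped, since in the pullback metric of \cite{GW} every branched cover preserves the diameters of continua.

In dimension three the idea is as follows. The branch line of $w$ is the fixed set of a deck transformation of $f$, and \eqref{BQS} forces this line to have bounded turning. We choose $h$ so that the image of the line passes twice through the points of an $M\times M$ array, once row by row and once column by column. Consider the deepest vertex of the filling which sees two points far apart in the array. By bounded turning it sees a whole row or a whole column, and this bounds $M$.

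\subsection{The local question and the degree}

Our last main theorem shows that quasiregular models need not exist even locally.

\begin{thm}
\label{thm:local}
Suppose that either $n\ge3$ and $d\ge4$, or $n=3$ and $d\ge2$. Then there is a branched cover $\s^n\to\s^n$ of degree $d$ which, at some point, is not locally equivalent to a quasiregular map.
\end{thm}

In dimension three this covers all possible degrees. We do not settle degrees two and three for $n\ge4$.

The example of degree two is built from the wild involution of Montgomery and Zippin \cite{MZ}, a variant of Bing's involution \cite{Bing}. The closest earlier result we know is that of Freedman and Starbird \cite{FS}, who show that no conjugate of Bing's involution is H\"older continuous. That involution reverses orientation and its orbit map is not a branched cover of spheres. Wild Cantor sets were used as obstructions in quasiconformal geometry already by Freedman and Skora \cite{FSk} and by Semmes \cite{Semmes}. Theorems \ref{thm:main}--\ref{thm:metric} use no wild topology.

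\subsection{Structure of the article}

Part \ref{part:prelim} contains the two general ingredients: a counting lemma in the hyperbolic filling (Section \ref{sec:grids}) and the bounded turning of fixed sets (Section \ref{sec:involutions}). Part \ref{part:constructions} contains the examples. We prove Theorems \ref{thm:main}--\ref{thm:metric} in Section \ref{sec:winding}, and Theorem \ref{thm:local} in Sections \ref{sec:local} and \ref{sec:two}. In the appendix we verify \eqref{BQS} for quasiregular maps, with the constants needed for Theorem \ref{thm:finite}.

\section*{Notation}

Open and closed balls are written $B(x,r)$ and $\bar B(x,r)$, and $\T\subset\C$ is the unit circle. Continua have more than one point. We use the same symbol for a path and its image.

A metric space $X$ is \emph{$\lambda$-linearly locally contractible}, for $\lambda\ge1$, if each ball $B(x,r)$ with $r<\diam X/\lambda$ is contractible in $B(x,\lambda r)$. A space $Y$ has \emph{$\lambda$-bounded turning} if any two distinct points $p,q$ lie in a continuum of diameter at most $\lambda d(p,q)$. It is \emph{$(C_0,s)$-doubling} if, for all $R\ge1$ and $\delta>0$, a closed ball of radius $R\delta$ contains at most $C_0R^s$ points with mutual distances at least $\delta$.

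\part{Preliminaries on fillings and involutions}
\label{part:prelim}

\section{Grids and hyperbolic fillings}
\label{sec:grids}

Let $Y$ be a $(C_0,s)$-doubling metric space. We use the hyperbolic filling $\widehat Y$ of Bourdon and Pajot \cite{BP}, keeping all levels $k\in\Z$ so that $Y$ may be unbounded. For each $k$, fix a maximal $2^{-k}$-separated subset of $Y$. The \emph{vertices of level $k$} are the balls of radius $2^{1-k}$ centered at its points. They cover $Y$, and any two points at distance at most $2^{-k}$ lie in a common vertex of level $k$. The edges of $\widehat Y$ will not be needed.

For $p\in Y$ and $R\ge1$, the \emph{shadow} $\Sh(p,k,R)$ is the set of vertices of level $k$ which meet $\bar B(p,R2^{-k})$. By doubling,
\begin{equation}
\label{eq:shadow}
\#\Sh(p,k,R)\le C_0(R+2)^s.
\end{equation}

\begin{defn}
An \emph{$M$-grid} in $Y$ is a family $(Z_{ij})_{1\le i,j\le M}$ of pairwise disjoint, non-empty compact sets. A \emph{row} consists of the members with a given first index, and a \emph{column} of those with a given second index. Members $Z_{ij}$ and $Z_{kl}$ are \emph{distant} if $|i-k|\ge2$ or $|j-l|\ge2$.
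\end{defn}

In the next lemma we pass to a vertex of maximal level and count in a shadow; a similar count appears in \cite[Section 13]{LP}.

\begin{lemma}[Grid lemma]
\label{lemma:grid}
Let $M\ge3$ and $A\ge1$, and let $(Z_{ij})$ be an $M$-grid in $Y$. Suppose that any two points $p$ and $q$ in distant members lie in a set of diameter at most $Ad(p,q)$ which meets all members of some row or all members of some column. Then
\[
M\le 2C_0(10A)^s.
\]
\end{lemma}

\begin{proof}
Call a vertex \emph{mixed} if it meets two distant members. Mixed vertices exist. Their levels are bounded from above, since the members are disjoint and compact. Take a mixed vertex of maximal level $k$, and points $p$ and $q$ in it which belong to distant members.

Since $d(p,q)\le 8\cdot 2^{-(k+1)}$, the ball $\bar B(p,8A\,2^{-(k+1)})$ meets all members of some row or column. Every second member of this row or column gives at least $M/2$ pairwise distant sets. Each of them meets a vertex in $\Sh(p,k+1,8A)$. These vertices are distinct, because no vertex of level $k+1$ is mixed. Now apply \eqref{eq:shadow}.
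\end{proof}

\section{Fixed sets of involutions}
\label{sec:involutions}

In this section we show that the fixed set of a deck transformation of a branched quasisymmetry has bounded turning, for the following class of involutions.

\begin{defn}
An involution $\iota$ of a metrizable space $X$, with fixed set $F$, is a \emph{half-turn} if $F$ is path-connected and locally path-connected, and there is a continuous function $\zeta\colon X\setminus F\to\T$ satisfying $\zeta\circ\iota=-\zeta$.
\end{defn}

The model is $\iota(z,t)=(-z,t)$ on $\R^n$ or $\s^n$, with $\zeta=z/|z|$. We begin with a topological lemma. It belongs to Smith theory \cite{Smith}, but for half-turns it has a short direct proof.

\begin{lemma}
\label{lemma:Smith}
Let $\iota$ be a half-turn of $X$, and let $U_1\subset U_2$ be open sets with $U_1$ contractible in $U_2$. Let $\alpha$ be a path from $x\in F$ to $y\in F$. Suppose that the loop formed by $\alpha$ and the reverse of $\iota\alpha$ lies in $U_1\cap\iota U_1$ and is null-homotopic there. Then $x$ and $y$ are joined by a path in $F\cap U_2$.
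\end{lemma}

\begin{proof}
Let $F_1$ be the path component of $x$ in $F\cap U_2$, and let $F_2=(F\cap U_2)\setminus F_1$. Both sets are closed in $U_2$. Suppose that $y\in F_2$.

The open sets $U_2\setminus F_1$ and $U_2\setminus F_2$ cover $U_2$ and intersect in $U_2\setminus F$. Thus $\zeta$ is the transition function of a principal $\T$-bundle over $U_2$. This bundle is trivial over $U_1$, since the inclusion $U_1\to U_2$ is null-homotopic. Hence there are continuous functions $\zeta_i\colon U_1\setminus F_i\to\T$, $i=1,2$, with $\zeta=\zeta_1\zeta_2$ on $U_1\setminus F$.

Let $W=U_1\cap\iota U_1$, and define $c\colon W\to\T$ by
\[
c=\frac{\zeta_1\circ\iota}{\zeta_1}\quad\text{on }W\setminus F_1,
\qquad
c=-\frac{\zeta_2}{\zeta_2\circ\iota}\quad\text{on }W\setminus F_2.
\]
The two formulas agree on $W\setminus F$, because $\zeta\circ\iota=-\zeta$. So $c$ is continuous, and
\[
c(x)=-1,\qquad c(y)=1,\qquad c\circ\iota=1/c.
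\]
The argument of $c$ therefore changes by an odd multiple $\theta$ of $\pi$ along $\alpha$, and by $-\theta$ along $\iota\alpha$. Along the loop it changes by $2\theta\ne0$. This is impossible, since the loop is null-homotopic in $W$.
\end{proof}

The metric input is the following consequence of \eqref{BQS}.

\begin{lemma}
\label{lemma:deck}
Let $f\colon X\to Y$ be a discrete branched $\eta$-quasisymmetry, and let $\iota$ be a homeomorphism of $X$ with $f\circ\iota=f$. Then, with $L=1/\eta^{-1}(1)$,
\begin{equation}
\label{eq:L}
\diam\iota D\le L\diam D
\end{equation}
for each continuum $D$ which contains a fixed point of $\iota$.
\end{lemma}

\begin{proof}
The continua $D$ and $\iota D$ meet, and they have the same image, which has positive diameter. So \eqref{BQS} gives $1\le\eta(\diam D/\diam\iota D)$.
\end{proof}

Combining the two lemmas, we obtain an analogue of Ahlfors's three-point condition for the fixed curve of a quasiconformal reflection \cite{Ahlfors}.

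\begin{prop}
\label{prop:turning}
Let $\iota$ be a half-turn of a $\lambda$-linearly locally contractible metric space $X$, and suppose that \eqref{eq:L} holds, with $L\ge1$, for all continua $D$ meeting $F$. If distinct points $x,y\in F$ are joined by a path $\alpha$ in $X$, then they are joined by a path $E$ in $F$ satisfying
\[
\diam E\le 10\lambda^2L^2\diam\alpha.
\]
\end{prop}

\begin{proof}
Let $r=\diam\alpha$. If $5\lambda^2L^2r\ge\diam X$, then any path in $F$ will do, so we assume the opposite.

By \eqref{eq:L}, the loop formed by $\alpha$ and $\iota\alpha$ lies in $B(x,2Lr)$. It therefore bounds a singular disk whose image $D$ lies in $B(x,2\lambda Lr)$. Applying \eqref{eq:L} to $D$, we find that
\[
D\cup\iota D\subset U_1:=B(x,5\lambda L^2r).
\]
Thus the loop is null-homotopic in $U_1\cap\iota U_1$. The ball $U_1$ is contractible in $U_2=B(x,5\lambda^2L^2r)$, and the claim follows from Lemma \ref{lemma:Smith}.
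\end{proof}

\begin{remark}
\label{rmk:local}
Let $x_0\in F$. If $\alpha$ lies in a small neighborhood of $x_0$, then so do all the sets $\iota\alpha$, $D$, $\iota D$, $U_1$, $U_2$, and $E$ in this proof. Hence Lemma \ref{lemma:deck} and Proposition \ref{prop:turning} have a local form. Suppose that the metrics are defined only near $x_0$ and $f(x_0)$, and that the hypotheses hold only for balls and continua in some neighborhood of $x_0$. Then the conclusion of the proposition holds, with the same constant, for all paths $\alpha$ in a sufficiently small neighborhood of $x_0$.
\end{remark}

\part{Constructions}
\label{part:constructions}

\section{Compositions of winding maps}
\label{sec:winding}

Let $n\ge3$. We write points of $\R^n$ also as $(x_1,\dots,x_n)$, so that $z=x_1+ix_2$ and $t=(x_3,\dots,x_n)$. Let $w$ be the winding map of the introduction, $\iota(z,t)=(-z,t)$ its deck transformation, and $F=\{z=0\}$ the fixed set of $\iota$. When we work in $\s^n$, the set $F$ includes $\infty$. Note that $w^{-1}(x)=\{x\}$ for $x\in F$.

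Let $v$ be the winding map which doubles angles in the $(x_2,x_3)$-plane. Its fibers are the orbits of
\[
\tau(x_1,\dots,x_n)=(x_1,-x_2,-x_3,x_4,\dots,x_n).
\]
The involution $\tau$ preserves $F$ and moves the half-space $H=\{x_3>0\}$ off itself.

\subsection{Transposing homeomorphisms}

We now describe the homeomorphisms to be placed between $w$ and $v$.

\begin{defn}
Let $h$ be a sense-preserving homeomorphism of $\R^n$ which is the identity outside a bounded subset of $H$. We say that $h$ \emph{transposes an $M$-array} if there are a ball $B(c,r)\subset H$ with $c\in F$, and radii $0<r_{ij}<r$, $1\le i,j\le M$, strictly increasing in the lexicographic order of $(i,j)$, for which the $(n-3)$-spheres $S_{ij}=F\cap\partial B(c,r_{ij})$ satisfy
\[
h(S_{ij})=S_{ji}.
\]
\end{defn}

For $n=3$, each $S_{ij}$ is a pair of points on the line $F$.

\begin{lemma}
\label{lemma:hM}
Let $M\ge3$, and let $B\subset H$ be a ball centered on $F$. Then there is a diffeomorphism $h_{M,B}$ of $\R^n$, with compact support in $B$, which transposes an $M$-array in $B$.
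\end{lemma}

\begin{proof}
After a similarity preserving $F$, it suffices to carry out the construction in the unit ball. Fix radii $r_{ij}\in(0,1)$ in lexicographic order, and consider the three-dimensional half-ball
\[
\Omega=\{(z,a)\in\C\times\R\colon a>0,\ |z|^2+a^2<1\}.
\]
Any permutation of finitely many points of $\Omega$ is realized by a compactly supported diffeomorphism. Choose such a diffeomorphism $\chi=(\chi',\chi'')$ with $\chi(0,r_{ij})=(0,r_{ji})$. The map
\[
(z,t)\mapsto\bigl(\chi'(z,|t|),\ \chi''(z,|t|)\,t/|t|\bigr)
\]
is the identity near $\{t=0\}$ and near the unit sphere. Extended by the identity, it is the required diffeomorphism.
\end{proof}

\subsection{The bound for the size of the array}

The following proposition is a quantitative version of Theorem \ref{thm:metric}. Note that $f=v\circ h\circ w$ satisfies $f^{-1}(\infty)=\{\infty\}$, so we may view it as a map of $\s^n$ or of $\R^n$.

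\begin{prop}
\label{prop:bound}
Suppose that $h$ transposes an $M$-array, $M\ge3$, and let $f=v\circ h\circ w$. Let $X$ and $Y$ be both $\s^n$ or both $\R^n$, equipped with metrics inducing the usual topology. Suppose that $X$ is $\lambda$-linearly locally contractible, that $Y$ is $(C_0,s)$-doubling and has $\lambda$-bounded turning, and that $f\colon X\to Y$ is a branched $\eta$-quasisymmetry. Then
\[
M\le 2C_0(10A)^s,\quad\text{where } A=2\lambda\,\eta(10\lambda^2L^2)\text{ and } L=1/\eta^{-1}(1).
\]
\end{prop}

\begin{proof}
Let $Z_{ij}=v(S_{ji})$. These sets form an $M$-grid in $Y$, since $v$ is injective on $H$. We have $v^{-1}Z_{ij}=S_{ji}\cup\tau S_{ji}$, and $h$ is the identity on $\tau H$. Hence
\begin{equation}
\label{eq:preimage}
f^{-1}Z_{ij}=S_{ij}\cup\tau S_{ji}\subset F,
\end{equation}
and $f$ maps each of $S_{ij}$ and $\tau S_{ji}$ onto $Z_{ij}$.

We verify the hypothesis of Lemma \ref{lemma:grid}. Let $p\in Z_{ij}$ and $q\in Z_{kl}$ lie in distant members. Interchanging $p$ and $q$ if necessary, we may assume that $k\ge i+2$ or $l\ge j+2$. Since $Y$ is locally path-connected and has $\lambda$-bounded turning, there is a path $\beta$ from $p$ to $q$ with $\diam\beta\le2\lambda d(p,q)$.

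Let $x$ be either preimage of $p$. Winding maps have the path lifting property, so $\beta$ has a lift $\alpha$ under $f$ which starts at $x$. By \eqref{eq:preimage}, both $x$ and the end point
\[
y\in S_{kl}\cup\tau S_{lk}
\]
of $\alpha$ lie in $F$. Since $f\circ\iota=f$, Lemma \ref{lemma:deck} and Proposition \ref{prop:turning} give a path $E\subset F$ from $x$ to $y$ with $\diam E\le10\lambda^2L^2\diam\alpha$. The continua $E$ and $\alpha$ meet, and so, by \eqref{BQS},
\[
\diam fE\le\eta(10\lambda^2L^2)\diam\beta\le A\,d(p,q).
\]
The set $fE$ contains $p$ and $q$. It remains to choose $x$ so that $fE$ meets a whole row or a whole column.

\smallskip
\noindent\emph{Case 1:} Suppose that $k\ge i+2$. We take $x\in S_{ij}$. For each $m$, the sphere $S_{i+1,m}$ separates $F$, with $S_{ij}$ inside and with both $S_{kl}$ and $\tau S_{lk}$ outside. Hence $E$ meets $S_{i+1,m}$, and $fE$ meets $Z_{i+1,m}$, for every $m$.

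\smallskip
\noindent\emph{Case 2:} Suppose that $l\ge j+2$. We take $x\in\tau S_{ji}$. For each $m$, the sphere $\tau S_{j+1,m}$ separates $F$, with $\tau S_{ji}$ inside and with both $\tau S_{lk}$ and $S_{kl}$ outside. Hence $fE$ meets $f(\tau S_{j+1,m})=Z_{m,j+1}$ for every $m$.

\smallskip
The claim now follows from Lemma \ref{lemma:grid}.
\end{proof}

\subsection{Proofs of the global theorems}

Let $e_3$ be the third coordinate vector. Given $a\in\{0,1\}$, consider the balls
\[
B_M=B\bigl((a+2^{-M})e_3,\ 2^{-M-2}\bigr),\qquad M\ge3.
\]
They are pairwise disjoint, lie in $H$, are centered on $F$, and converge to $ae_3$. Let $h^a$ be the map which agrees with $h_{M,B_M}$ on each $B_M$ and is the identity elsewhere. Then $h^a$ is a homeomorphism of $\s^n$, smooth outside $ae_3$, and it transposes an $M$-array for every $M\ge3$. We set
\[
f^a=v\circ h^a\circ w.
\]
This is a branched cover of degree four. The map in Theorems \ref{thm:main} and \ref{thm:metric} is $f=f^1$.

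\begin{proof}[Proof of Theorem \ref{thm:metric}]
Suppose that $\psi\circ f^1\circ\phi^{-1}\colon X\to Y$ is a branched quasisymmetry. Pull the metrics of $X$ and $Y$ back to $\s^n$ by $\phi$ and $\psi$. Proposition \ref{prop:bound} then bounds $M$, whereas $h^1$ transposes arrays of all sizes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $f_M=v\circ h_{M,B_M}\circ w$. This map is quasiregular, as a composition of quasiregular maps. Suppose that $g=\psi\circ f_M\circ\phi^{-1}$ is $K$-quasiregular, and let $\kappa=K^{1/(n-1)}$. After composing with M\"obius transformations, we may assume that $\phi$ and $\psi$ fix $\infty$. Then $g$ restricts to a $K$-quasiregular map $\R^n\to\R^n$ of multiplicity four. By Lemma \ref{lemma:QR}, it is a branched $\eta$-quasisymmetry with
\[
\eta(t)=e^{C\kappa}\max\{t^{1/\kappa},t^{C\kappa}\},\qquad C=C(n).
\]

We apply Proposition \ref{prop:bound} to the pullbacks of the Euclidean metric by $\phi$ and $\psi$. Here $\lambda=1$, $s=n$, and $C_0=C_0(n)$. Moreover $L=e^{C\kappa^2}$, and so $A\le e^{C'\kappa^3}$ with $C'=C'(n)$. We conclude that $\log M\le C''(n)\kappa^3$, which is the claim.
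\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The previous proof uses only that the middle homeomorphism transposes an $M$-array. So a $K$-quasiregular map equivalent to $f^1$ would satisfy $K\ge c(\log M)^{(n-1)/3}$ for every $M$. Hence there is no such map.

For the second claim, note that $w^{-1}(e_3)=\{e_3\}$. Near any other point, $f^1$ is a composition of winding maps and a diffeomorphism, and hence quasiregular. The map $v\circ h^1$ is injective near $e_3$, so near $e_3$ the map $f^1$ is topologically equivalent to a restriction of $w$.
\end{proof}

\begin{remark}
The dilatation of $h_{M,B}$ can be taken independent of the radius of $B$, and the balls $B_M$ may be replaced by much smaller concentric ones. Thus, given any increasing function $\Phi$, we may arrange that $\Phi$ of the pointwise dilatation of $f^1$ is integrable over $\s^n$. In this sense the example fails to be quasiregular as narrowly as possible.
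\end{remark}

\section{A local obstruction}
\label{sec:local}

In this section we prove Theorem \ref{thm:local} for $d\ge4$. We move the accumulation point of the arrays to the branch set of $v$, where the two sheets of $v$ come together.

\begin{prop}
\label{prop:germ}
The map $f^0$ is not locally equivalent to a quasiregular map at the origin.
\end{prop}

\begin{proof}
Suppose that $\psi\circ f^0\circ\phi^{-1}$ is quasiregular, where $\phi$ and $\psi$ are embeddings of neighborhoods of $0$ into $\R^n$. We give these neighborhoods the metrics induced by $\phi$ and $\psi$. By Lemma \ref{lemma:QR}, the map $f^0$ is a branched $\eta$-quasisymmetry near $0$ for some $\eta$.

We repeat the proof of Proposition \ref{prop:bound} for the array in $B_M$, taking for $\beta$ the straight segment in the chart $\psi$. As $M\to\infty$, the grids $(Z_{ij})$ and the segments $\beta$ converge to $0$. So do the lifts $\alpha$, since $0$ is the only preimage of $0$ under $f^0$. For large $M$, the path $E$ is therefore provided by Remark \ref{rmk:local}, and both $E$ and $\alpha$ lie in the neighborhood where \eqref{BQS} holds. The rest of the proof is unchanged. It bounds $M$ in terms of $\eta$ and $n$, which is a contradiction.
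\end{proof}

The degree is raised by the standard device of adding a sheet.

\begin{lemma}
\label{lemma:sheet}
Let $f\colon\s^n\to\s^n$ be a branched cover of degree $d$ and let $x_0\in\s^n$. Then there is a branched cover $\s^n\to\s^n$ of degree $d+1$ which is topologically equivalent to $f$ near $x_0$.
\end{lemma}

\begin{proof}
The map $f$ is a local homeomorphism on a dense open set. So there is a closed topological ball $D$, not containing $x_0$, which $f$ maps onto a round ball $D'$ and near which $f$ is injective. Let $w'$ be $w$ followed by a M\"obius transformation which takes the branch values into $\intr D'$. The preimage of $\s^n\setminus \intr D'$ under $w'$ consists of two balls, each mapped homeomorphically. Removing the interior of one of them leaves a closed ball $D''$. We replace $D$ by $D''$, gluing along the boundary by $f^{-1}\circ w'$, and we replace $f|_D$ by $w'|_{D''}$. The new domain is a sphere, and the new map is a branched cover of degree $d+1$.
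\end{proof}

Proposition \ref{prop:germ} and Lemma \ref{lemma:sheet} prove Theorem \ref{thm:local} for $n\ge3$ and $d\ge4$.

\section{Degree two in dimension three}
\label{sec:two}

A map of degree two has no second sheet on which to transpose an array. Instead, we force distant arcs of the branch curve to come close to each other by placing linked Cantor sets on them.

\subsection{The Montgomery--Zippin decomposition}

Let $T=\T\times\overline{\mathbb D}\subset\C^2$ be the solid torus, with the involution $\sigma(a,b)=(\bar a,\bar b)$. The fixed set of $\sigma$ consists of the arcs $A_0=\{1\}\times[-1,1]$ and $A_1=\{-1\}\times[-1,1]$.

In the half $\{\operatorname{Im}a\ge0\}$ of $T$, take two disjoint arcs forming a simple clasp, one with both ends on $A_0$ and the other with both ends on $A_1$. Together with their images under $\sigma$, they form a closed chain of two circles running once around $T$. Let $T_0,T_1\subset\intr T$ be disjoint, thin, invariant tubular neighborhoods of these circles. Each $T_j$ is equivariantly diffeomorphic to $T$ and meets the fixed set only in $A_j$. Iterating, we obtain nested invariant solid tori $T_\omega$, indexed by binary words $\omega$. Let
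\[
\cN=\bigcap_{k\ge0}\ \bigcup_{|\omega|=k}T_\omega.
\]

We use the following classical result. It is proved by Bing's shrinking argument \cite{Bing}, which Montgomery and Zippin \cite{MZ} adapted to the rotationally symmetric chain.

\begin{thm}[Bing, Montgomery--Zippin]
\label{thm:Bing}
The space obtained from $T$ by collapsing each component of $\cN$ to a point is homeomorphic to $T$, by a homeomorphism which is the identity on $\partial T$.
\end{thm}

The same statement holds for the $3$-ball $T/\sigma$ and the set $\cN/\sigma$, for a simpler reason. The sets $T_\omega/\sigma$ are nested tame $3$-balls, and they can be matched, one generation at a time, with nested round balls whose radii tend to zero; see also \cite[Section 9]{Daverman}.

We need two further observations. First, each component of $\cN$ is invariant, and it meets $A_0\cup A_1$ in a nested intersection of arcs, hence in a non-empty connected set.

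Second, the manifold $P=T\setminus\intr(T_0\cup T_1)$ is irreducible and has incompressible boundary. Indeed, a smooth $2$-sphere in $\intr P$ bounds a ball in $T$. In the universal cover of $T$, the lifts of $T_0$ and $T_1$ form an infinite chain in which consecutive members have linking number $\pm1$. A lift of the ball which contained one member would contain all of them, so the ball lies in $P$. Finally, an irreducible orientable $3$-manifold with a compressible boundary torus is a solid torus, and $P$ has three boundary components. We refer to Hempel \cite{Hempel} for the facts on $3$-manifolds used here and below.

\subsection{The map}

Let $\iota$ be the half-turn of $\s^3$ about the circle $F=\{z=0\}\cup\{\infty\}$. Fix pairwise disjoint balls $B_M$, $M\ge3$, centered on $F$ and converging to $0$.

For each $M$, choose disjoint compact intervals $I_1<\dots<I_M$ in $F\cap B_M$. Choose disjoint smooth arcs $a_1,\dots,a_M$ in $B_M$, so that $a_i$ has its ends in the interior of $I_i$ and otherwise lies in $\{x_1>0\}$. Let $c_i$ be the closed curve formed by $a_i$ and a subinterval of $I_i$. We choose the arcs so that $\lk(c_i,c_j)=1$ for all $i\ne j$, and so that the invariant knots $\gamma_i=a_i\cup\iota a_i$ are smooth. As cycles, $\gamma_i=c_i-\iota c_i$. The curves $c_i$ and $\iota c_j$ lie in opposite closed half-spaces, and $\iota$ preserves orientation. Hence
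\begin{equation}
\label{eq:lk}
\lk(\gamma_i,\gamma_j)=2\qquad\text{for }i\ne j.
\end{equation}

Let $T^i\subset B_M$ be disjoint invariant tubular neighborhoods of the knots $\gamma_i$, with $T^i\cap F\subset I_i$. We identify $(T^i,\iota)$ with $(T,\sigma)$ and let $\cN^i\subset T^i$ be the copy of $\cN$. We suppress $M$ from this notation.

Let $\pi\colon\s^3\to X$ be the quotient map which collapses each component of each $\cN^i$, for all $M$, to a point. The involution $\iota$ induces an involution $\hat\iota$ of $X$. Let
\[
f\colon X\to X/\hat\iota
\]
be the orbit map. The diameters of the tori $T^i$ tend to zero as $M\to\infty$. By Theorem \ref{thm:Bing} and its counterpart for $T/\sigma$, both $X$ and $X/\hat\iota$ are therefore $3$-spheres. The map $f$ is open and at most two-to-one. With suitable orientations it is a branched cover of degree two.

The fixed set of $\hat\iota$ is $\hat F=\pi F$. By the first observation above, $\pi|_F$ is monotone and $\hat F$ is a simple closed curve. The function $z/|z|$ descends to $X\setminus\hat F$, so $\hat\iota$ is a half-turn. For each $M$, the Cantor sets $\cC_i=\pi\cN^i$, $1\le i\le M$, lie in disjoint arcs of the line $\hat F\setminus\{\pi(\infty)\}$, in the order of their indices.

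\begin{lemma}
\label{lemma:linked}
For each $M$ and $i\ne j$, no embedded $2$-sphere in $X\setminus(\cC_i\cup\cC_j)$ separates $\cC_i$ from $\cC_j$.
\end{lemma}

\begin{proof}
Applying Theorem \ref{thm:Bing} in all the other tori, we see that $X\setminus(\cC_i\cup\cC_j)$ is homeomorphic to $\s^3\setminus(\cN^i\cup\cN^j)$. The latter space is an increasing union of compact manifolds, each obtained from the exterior of the link $\gamma_i\cup\gamma_j$ by attaching copies of $P$ along boundary tori. By \eqref{eq:lk}, this exterior is irreducible, and so it has incompressible boundary. Gluing irreducible manifolds along incompressible surfaces preserves irreducibility. By the sphere theorem, $\pi_2(X\setminus(\cC_i\cup\cC_j))=0$. A sphere separating $\cC_i$ from $\cC_j$ would be non-trivial even in homology.
\end{proof}

We can now complete the proof of Theorem \ref{thm:local}.

\begin{proof}[Proof of Theorem \ref{thm:local} for $n=3$]
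By Lemma \ref{lemma:sheet}, it suffices to show that $f$ is not locally equivalent to a quasiregular map at $x_0=\pi(0)$. Suppose that it is, and use the corresponding charts as Euclidean coordinates near $x_0$ and $f(x_0)$. By Lemma \ref{lemma:QR}, the map $f$ is a branched quasisymmetry near $x_0$.

We apply Remark \ref{rmk:local} to straight segments $\alpha$. This gives a constant $A\ge1$ with the following property: if $x,y\in\hat F$ are close enough to $x_0$, then the arc of $\hat F\setminus\{\pi(\infty)\}$ between them has diameter at most $A|x-y|$.

Let $M$ be large, so that $\cC_1,\dots,\cC_M$ are close to $x_0$. Let $\cC_m$ be one of these sets with the smallest diameter $r>0$, and fix $x\in\cC_m$. By Lemma \ref{lemma:linked}, the sphere $\partial B(x,2r)$ does not separate $\cC_m$ from any $\cC_i$. So there are points
\[
y_i\in\cC_i\cap\bar B(x,2r),\qquad 1\le i\le M.
\]
If $j\ge i+2$, then the arc between $y_i$ and $y_j$ contains $\cC_{i+1}$, and hence $|y_i-y_j|\ge r/A$. Thus $\bar B(x,2r)$ contains at least $M/2$ points with mutual distances at least $r/A$. Comparing volumes, we obtain $M\le2(4A+1)^3$. This is a contradiction for large $M$.
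\end{proof}

\part{Appendix}

\appendix

\section{Quasiregular maps and branched quasisymmetry}

The following lemma is a Euclidean case of a theorem of Guo and Williams \cite{GW}; see also the appendix of \cite{LP}. We include the standard modulus argument in order to record the constants.

\begin{lemma}
\label{lemma:QR}
Let $g\colon\Omega\to\R^n$ be a non-constant $K$-quasiregular map on a domain $\Omega\subset\R^n$, taking each value at most $N$ times. Let $B=B(x_0,\rho)$ be a ball with $\bar B(x_0,5\rho)\subset\Omega$. Then $g|_B$ is a branched $\eta$-quasisymmetry with
\[
\eta(t)=e^{C\kappa}\max\{t^{1/\kappa},t^{C\kappa}\},
\]
where $\kappa=K^{1/(n-1)}$ and $C=C(n,N)\ge1$. In particular, if $\Omega=\R^n$, then $g$ is a branched $\eta$-quasisymmetry.
\end{lemma}

\begin{proof}
Let $E,E'\subset B$ be continua with a common point $x$. Write $r=\diam E'$ and $R=\diam gE'>0$, and for $0<u\le2\rho$ let
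\[
m(u)=\max_{|y-x|\le u}|g(y)-g(x)|.
\]
We claim that
\begin{equation}
\label{eq:growth}
m(u)\le(2+u/r)^{C_1\kappa}R,\qquad C_1=C_1(n,N).
\end{equation}

We may assume that $m(u)>R$. Let $a$ be a point where the maximum is attained, and consider the ray which starts at $g(a)$ and points away from $g(x)$. A maximal lift of this ray starting at $a$ leaves every compact subset of $\Omega$; see \cite[Section II.3]{Ri}. It therefore contains a continuum $G\subset\bar B(x_0,5\rho)$ with $a\in G$ and $\diam G\ge2\rho\ge r$. On $G$ we have $|g-g(x)|\ge m(u)$. In particular, $G$ and $E'$ are disjoint, and $\dist(G,E')\le u$.

Let $\Gamma$ be the family of paths joining $G$ to $E'$ in $\bar B(x_0,5\rho)$. The Loewner estimate for balls \cite[Sections 5 and 7]{Vuorinen} gives
\[
\nmod_n\Gamma\ge c(n)\bigl(\log(2+u/r)\bigr)^{1-n}.
\]
Each path in $g\Gamma$ crosses the ring about $g(x)$ with radii $R$ and $m(u)$. By the $K_O$-inequality \cite[Theorem II.2.4]{Ri},
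\[
\nmod_n\Gamma\le NK\nmod_n g\Gamma\le NK\omega_{n-1}\bigl(\log(m(u)/R)\bigr)^{1-n},
\]
where $\omega_{n-1}$ is the area of the unit sphere. The two estimates yield \eqref{eq:growth}.

Now let $t=\diam E/r$, so that $\diam gE\le2m(tr)$. For $t\ge1$, \eqref{eq:growth} gives
\[
\diam gE\le2(3t)^{C_1\kappa}R.
\]
For $t<1$, the Schwarz lemma for quasiregular maps \cite[Section 11]{Vuorinen} gives $m(tr)\le C(n)t^{1/\kappa}m(r)$, and hence
\[
\diam gE\le2C(n)3^{C_1\kappa}t^{1/\kappa}R.
\]
This proves the lemma.
\end{proof}

\end{document}
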